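\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,enumitem}
\setlist[enumerate,1]{label={\roman*.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gahat}{\hat{\mathbb{G}}_a}
\newcommand{\Gmhat}{\hat{\mathbb{G}}_m}
\newcommand{\sone}{\mathbf{S}^1}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\sHKR}{\mathsf{HKR}}
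\newcommand{\sTate}{\mathsf{Tate}}
\newcommand{\sHdR}{\mathsf{HdR}}
\newcommand{\sdRHP}{\mathsf{dRHP}}
\newcommand{\Xtilde}{\tilde X}
\DeclareMathOperator{\Bock}{Bock}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\title{On the differentials and degeneration of the Hodge quartet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Four spectral sequences connect the Hodge cohomology of a smooth variety to its periodic cyclic homology. In every characteristic \(p>0\), we construct a smooth projective variety lifting to \(W(k)\) for which the Hodge-de Rham and Hochschild-Kostant-Rosenberg (HKR) spectral sequences both degenerate, but the noncommutative Hodge-de Rham spectral sequence does not. Of the ten patterns of degeneration allowed by counting dimensions, we realize eight; the other two remain open. For liftable varieties, we prove a formula for the first differential of the de Rham-HP spectral sequence, and of the HKR spectral sequence of a formal group of any finite height. We also show that the HKR decomposition fails for some Frobenius split Calabi-Yau varieties.
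\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hochschild homology and periodic cyclic homology are the noncommutative counterparts of Hodge and de Rham cohomology. In characteristic zero, the two points of view differ only by a regrading. In characteristic \(p\), they differ by spectral sequences which need not degenerate. This paper studies how far apart the commutative and noncommutative pictures can be.

Let \(k\) be an algebraically closed field of characteristic \(p>0\) and let \(X/k\) be a smooth variety. The four theories are linked by the spectral sequences
\[
\begin{tikzcd}[column sep=large]
& H^*_{\dR}(X) \arrow[dr,dashed,"\sdRHP"] & \\
H^*(X,\Omega^*_X) \arrow[ur,dashed,"\sHdR"] \arrow[dr,dashed,"\sHKR"'] & & \HP_*(X) \\
& \HH_*(X) \arrow[ur,dashed,"\sTate"'] &
\end{tikzcd}
\]
which Antieau, Bhatt, and Mathew call the \emph{Hodge quartet} \cite[\S3]{ABM21}. They are the Hodge-de Rham, de Rham-HP, Hochschild-Kostant-Rosenberg, and Tate spectral sequences. The last depends only on the category of perfect complexes, and is also called the noncommutative Hodge-de Rham spectral sequence.

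Mundinger proved that \(\sHKR\) has no differentials before page \(p\), and that if \(X\) lifts to \(W_2(k)\), then \(d_p\) is the commutator of an operation \(V\) with the Bockstein \cite[Theorem A]{Mun}. He asked whether this extends to the rest of the quartet. He also predicted a formula of the same shape for the \(E\)-HKR spectral sequence, in which the formal multiplicative group is replaced by another formal group \(E\) \cite[\S5.4]{Mun}. We prove such formulas for \(E\)-HKR and for \(\sdRHP\).

\begin{theoremalpha}\label{thm:formula}
Let \(X/k\) be a smooth variety.
\begin{enumerate}
\item Let \(E/k\) be a one-dimensional formal group of height \(h<\infty\), and let \(q=p^h\). In the \(E\)-HKR spectral sequence, \(d_r=0\) for \(r<q\). There is a natural operation \(V_h:H^s(X,\Omega^j)\to H^{s+q-1}(X,\Omega^{j+q-1})\) such that if \(X\) has a lift \(\Xtilde/W_2(k)\), then
\[ d_q=a\,[V_h,\Bock_{\Xtilde}], \]
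where \(a\in k^\times\) does not depend on \(X\).
\item In the de Rham-HP spectral sequence, \(d_r=0\) for \(r<p\). There is a natural operation \(V:H^m_{\dR}(X)\to H^{m+2p-2}_{\dR}(X)\) such that if \(X\) has a lift \(\Xtilde/W_2(k)\), then
\[ d_p=a\,[V,\Bock_{\Xtilde}]:H^m_{\dR}(X)\to H^{m+2p-1}_{\dR}(X), \]
where \(a\) is the constant of part i.\ for \(E=\Gmhat\).
\end{enumerate}
\end{theoremalpha}

The vanishing in part i.\ and the operation \(V\) in part ii.\ already appear in \cite[\S\S5.4--5.5]{Mun}. The formulas are analogues of Milnor's expression for the primitive \(Q_h\) in the Steenrod algebra as a commutator with the Bockstein \cite{Mil58}.

Theorem \ref{thm:formula} might suggest that \(\sdRHP\) degenerates whenever \(\sHKR\) and \(\sHdR\) do. This is false. For \(X\) smooth and projective, let \(N(X)\) be the set of members of the quartet which do \emph{not} degenerate. Counting dimensions along the two sides of the square shows
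\begin{equation}\label{eq:count}
N(X)\cap\{\sHKR,\sTate\}=\emptyset \iff N(X)\cap\{\sHdR,\sdRHP\}=\emptyset.
\end{equation}
Ten subsets of the quartet satisfy \eqref{eq:count}.

\begin{theoremalpha}\label{thm:patterns}
Let \(p\) be any prime.
\begin{enumerate}
\item There is a smooth projective variety \(X/k\) of dimension \(2p\), lifting to \(W(k)\), with \(N(X)=\{\sTate,\sdRHP\}\). That is, its Hodge-de Rham and HKR spectral sequences degenerate, but its noncommutative Hodge-de Rham spectral sequence does not.
\item Every subset satisfying \eqref{eq:count} equals \(N(X)\) for some smooth projective variety \(X/k\), except possibly the two which contain \(\sHdR\) but not \(\sTate\).
\item If \(X\) is ordinary in the sense of Bloch and Kato, then \(\sHdR\) and \(\sTate\) degenerate, and \(\sdRHP\) is the \(2\)-periodization of \(\sHKR\).
\end{enumerate}
\end{theoremalpha}

Theorem \ref{thm:patterns} falls short of a complete classification: we do not know whether noncommutative degeneration implies commutative degeneration (Question \ref{q:last}).

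Here is how this compares to earlier work. Antieau, Bhatt, and Mathew showed that \(\sHKR\) and \(\sdRHP\) can fail to degenerate \cite{ABM21}, and Petrov showed that \(\sHdR\) can fail to degenerate for a liftable variety \cite{Pet23}. In the other direction, Kaledin proved that \(\sTate\) degenerates for liftable categories of small Hochschild amplitude \cite{Kal17,Mat20}, and Matsumoto proved degeneration theorems in mixed characteristic \cite{Mats26}. All four sequences degenerate if \(\sHdR\) does and crystalline cohomology is torsion-free (see \cite{Moo25}). By Theorem \ref{thm:patterns}.i, torsion-freeness cannot be replaced here by liftability, even when \(\sHKR\) is known to degenerate.

Petrov also proved that \(\sHdR\) degenerates for Frobenius split smooth proper varieties of any dimension \cite{Pet25}. There is no such theorem for \(\sHKR\), even for Calabi-Yau varieties.

\begin{theoremalpha}\label{thm:CY}
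For every \(p\) and every \(h\geq1\), there is a smooth projective Frobenius split variety \(X/k\) which lifts to \(W(k)\), has \(\omega_X\cong\OO_X\) and \(H^i(X,\OO_X)=0\) for \(0<i<\dim X\), and satisfies:
\begin{enumerate}
\item \(d_{p^i}\neq0\) in the \(E\)-HKR spectral sequence for every \(E\) of height \(i\leq h\);
\item \(\sHdR\) degenerates, but \(\sHKR\) and \(\sdRHP\) do not;
\item the HKR decomposition of Hochschild cohomology fails:
\[ \dim \HH^*(X)<\textstyle\sum_{s,j}\dim H^s(X,\wedge^jT_X). \]
\end{enumerate}
\end{theoremalpha}

The proof of Theorem \ref{thm:formula} follows Mundinger's idea of treating the filtered circle of \cite{MRT22,Rak20} as a deformation of its special fiber. Instead of computing the deformation class, we trivialize \(p\) times it by a change of coordinates. This works at every height and respects the group structure of the circle.

The varieties in Theorems \ref{thm:patterns} and \ref{thm:CY} come from the Godeaux-Serre construction \cite{Ser58,Ray79}, as in \cite{ABM21}. The additional task is to prove that some of their spectral sequences \emph{do} degenerate. We do this by combining weak Lefschetz with duality; Antieau and Vezzosi used duality in a similar way in dimension \(p\) \cite{AV20}. The nonzero differential in Theorem \ref{thm:patterns}.i has a simple origin. A homomorphism \(y:G\to\Ga\) gives a class in \(H^1(BG,\OO)\). Its de Rham differential sees only the derivative of \(y\), whereas Connes' operator sees the function \(y\) itself. The \(p\)-torsion of a supersingular elliptic curve has a nonzero such homomorphism with zero derivative.

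Open problems are collected in \S\ref{sec:future}.

\section{Preliminaries}

\subsection{Conventions}

Throughout, \(k\) is algebraically closed of characteristic \(p>0\), and \(W_2=W_2(k)\). Varieties are connected. Functors and loop spaces are derived, and cohomology theories are relative to \(k\) unless another base is given. We write \(\Hdg(X)=\bigoplus_{s,j}H^s(X,L\Omega^j_X)\), and a class in \(H^s(X,L\Omega^j_X)\) has \emph{degree} \(s+j\).

\subsection{The Hodge quartet}

We use the definitions of \cite[\S3]{ABM21}. The spectral sequences \(\sHKR\), \(\sHdR\), and \(\sdRHP\) are multiplicative, and they are natural for maps of smooth stacks.

The HKR differentials have the form \(d_r:H^s(\Omega^j)\to H^{s+r}(\Omega^{j+r-1})\) with \(r\geq2\). They vanish on \(H^*(\OO)\), since \(\OO\) is a summand of the Hochschild homology sheaf. The sequence \(\sdRHP\) starts from \(H^*_{\dR}[u^{\pm1}]\), where the periodicity class \(u\) is a permanent cycle. We therefore view its differentials as maps \(d_r:H^m_{\dR}\to H^{m+2r-1}_{\dR}\) with \(r\geq2\). Thus \(d_r\) has degree \(2r-1\) in \(\sHKR\) and \(\sdRHP\), and degree \(1\) in \(\sHdR\). The first differential of \(\sTate\) is Connes' operator \(B\).

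Let \(X\) be smooth and projective. First Chern classes are permanent cycles in \(\sHKR\), \(\sHdR\), and \(\sdRHP\), because they are differences of classes pulled back from projective spaces. Put \(\dim\HP=\dim\HP_0+\dim\HP_1\). Then
\begin{equation}\label{eq:dims}
\dim\Hdg\geq\dim\HH\geq\dim\HP,\qquad \dim\Hdg\geq\dim H_{\dR}\geq\dim\HP,
\end{equation}
and each spectral sequence degenerates exactly when the corresponding inequality is an equality. This gives \eqref{eq:count}. All four dimensions are multiplicative by the K\"unneth formula, so
\begin{equation}\label{eq:product}
N(X\times Y)=N(X)\cup N(Y).
\end{equation}

\subsection{Duality}

\begin{lemma}\label{lem:duality}
Let \(X/k\) be smooth projective of dimension \(n\), and consider one of \(\sHKR\), \(\sHdR\), and \(\sdRHP\).
\begin{enumerate}
\item No differential hits the line in degree \(2n\), and on every page multiplication into this line is a perfect pairing.
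\item If \(d_r\) has degree \(e\), then \(d_r\) on degree \(m\) is, up to sign, adjoint to \(d_r\) on degree \(2n-m-e\).
\item The spectral sequence degenerates if every class of degree less than \(n\) is a permanent cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(x\in X\) be a closed point. The skyscraper sheaf \(\OO_x\) has a class in \(\HC^-_0\) with supports at \(x\). The graded pieces of the motivic filtration on this theory are \(R\Gamma_x(\Omega^{\geq i})[2i]\). The local cohomology of a vector bundle at \(x\) lies in degree \(n\), so \(H^{2i}_x(\Omega^{\geq i})=0\) for \(i<n\). Hence the class of \(\OO_x\) lies in filtration \(n\).

Its images in \(\HH_0(X)\) and \(\HP_0(X)\) are nonzero, since they push forward to \(\chi(\OO_x)=1\). Therefore the top class survives in \(\sHKR\) and \(\sdRHP\). In particular \(H^{2n}_{\dR}(X)\neq0\), so it also survives in \(\sHdR\).

The pairing on the initial page is perfect by Serre or Poincar\'e duality. Since \(d_r\) is a derivation which does not hit the top class, it is self-adjoint up to sign. So the pairing is perfect on the next page too. This proves i.\ and ii. For iii., note that \(m<n\) or \(2n-m-e<n\).
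\end{proof}

\section{The first differential}

\subsection{Circles of formal groups}

Let \(F\) be a one-dimensional formal group over a \(\Z_{(p)}\)-algebra \(A\). Its \emph{circle} is the group stack \(\sone_F=BF^\vee\), where \(F^\vee\) is the Cartier dual. For an affine \(A\)-scheme \(X\), let \(\HH^F(X/A)\) be the ring of functions on the mapping stack from \(\sone_F\) to \(X\). Extend this to schemes by Zariski descent. It carries an action of \(\sone_F\) and commutes with base change in \(A\). See \cite[\S6.3]{MRT22} and \cite{Mou24}.

Suppose that \(A\) is graded and that \(F\) is given by a homogeneous group law with coordinate of weight \(1\). Then all these objects are graded. For \(F=\Gahat\) and \(X\) smooth over a ring in weight zero, the weight \(i\) parts of \(\HH^F\) and of its homotopy fixed points are
\begin{equation}\label{eq:graded}
R\Gamma(X,\Omega^i)[i]\qquad\text{and}\qquad R\Gamma(X,\Omega^{\geq i})[2i]
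\end{equation}
respectively \cite[\S5]{MRT22}.

A formal group law \(E\) over \(k\) gives the homogeneous law
\[ E_\lambda(v,w)=\lambda^{-1}E(\lambda v,\lambda w) \]
over \(k[\lambda]\), where \(\lambda\) has weight \(-1\). The graded \(k[\lambda]\)-module \(\HH^{E_\lambda}\) is the Rees module of a filtration on \(\HH^E\), whose spectral sequence is the \emph{\(E\)-HKR spectral sequence}. For \(E=\Gmhat\), this is the HKR filtration, and the homotopy fixed points give the motivic filtration on \(\HC^-\) \cite[Theorem 5.4.1]{MRT22}, \cite{Rak20}.

Now fix a smooth variety \(X/k\) of dimension \(n\), together with a lift \(\Xtilde\) whenever \(W_2\) appears. We use the graded rings \(A=A_0[\eta]/\eta^m\), where \(A_0\) is \(k\) or \(W_2\) and \(\eta\) has negative weight. For a homogeneous law \(F\) over \(A\), let \(M(F)\) denote either \(\HH^F(X_A/A)\) or its homotopy fixed points. The arguments below apply to both choices.

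\begin{lemma}\label{lem:basechange}
The formation of \(M(F)\) commutes with base change along graded maps between these rings.
\end{lemma}

\begin{proof}
Only the fixed points need an argument. Write \(H=\HH^F(X_A/A)\). Since \(\eta\) is nilpotent, \(H\) has weights at most \(n\). For a graded \(A\)-module \(N\), consider the map
\[ H^{h\sone_F}\otimes_AN\to(H\otimes_AN)^{h\sone_F}. \]
It is an equivalence if \(N\) is perfect. If \(N\) has weights at most \(-w\), then both sides have weights at most \(n-w\), because functions on \(\sone_F\) have nonpositive weights. The module \(A_0\) has a free resolution with finitely many generators in each weight, so the map is an equivalence for \(N=A_0\).

Given \(A\to A'\), it suffices to test the base change map after reducing to \(A'_0\), as \(A'\to A'_0\) has nilpotent kernel. By the previous paragraph, it then becomes the base change map for the complexes \eqref{eq:graded}, which is an equivalence.
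\end{proof}

\subsection{Proof of Theorem \ref{thm:formula}}

Let \(q=p^h\), let \(\eta\) have weight \(1-q\), and put
\[ C_q(v,w)=\frac{(v+w)^q-v^q-w^q}{p},\qquad D(v,w)=v+w+\eta\, C_q(v,w). \]
Since \(C_q\) is a symmetric \(2\)-cocycle, \(D\) is a homogeneous formal group law over \(\Z[\eta]/\eta^2\). The series \(\phi(v)=v+\eta v^q\) satisfies
\begin{equation}\label{eq:phi}
\phi(v+w)=\phi(v)+\phi(w)+p\eta\,C_q(\phi(v),\phi(w)).
\end{equation}
So \(\phi\) is an isomorphism from \(\Gahat\) to the base change of \(D\) along \(\eta\mapsto p\eta\). Modulo \(p\), it is an automorphism of \(\Gahat\).

\begin{definition}
The automorphism \(\phi\) of \(\Gahat\) over \(k[\eta]/\eta^2\) acts on \(M(\Gahat)\) by \(1+\eta V_h\). This defines an operation \(V_h\) of weight \(q-1\) on the complexes \eqref{eq:graded}. We write \(V=V_1\).
\end{definition}

Up to sign, \(V\) is the operation of \cite{Mun}. On the fixed points, \(V\) is a derivation, and \(V(u)=0\) for weight reasons. So the operation it induces on de Rham cohomology is the same in all sufficiently negative weights.

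\begin{proof}[Proof of Theorem \ref{thm:formula}]
By Lazard's classification \cite{Haz78}, a formal group of height \(h\) has a coordinate in which
\[ E(v,w)\equiv v+w+aC_q(v,w)\pmod{(v,w)^{q+1}},\qquad a\in k^\times. \]
Modulo \(\lambda^q\), the law \(E_\lambda\) is therefore the base change of \(D\) along \(\eta\mapsto a\lambda^{q-1}\).

Represent \(M(D)\) over \(k[\eta]/\eta^2\) by a semifree complex \((\bar M[\eta]/\eta^2,\ \partial+\eta\bar e)\). Fixed points commute with reduction modulo \(\lambda^q\). So by Lemma \ref{lem:basechange}, the Rees module modulo \(\lambda^q\) is
\[ \bigl(\bar M[\lambda]/\lambda^q,\ \partial+a\lambda^{q-1}\bar e\bigr). \]
Thus \(d_r=0\) for \(r<q\), and \(d_q=a\bar e\).

Now suppose that \(\Xtilde\) is given. We may take the complex above to be the reduction of a semifree model \((M[\eta]/\eta^2,\ \partial+\eta e)\) for \(M(D)\) over \(W_2[\eta]/\eta^2\). By \eqref{eq:phi} and Lemma \ref{lem:basechange}, \(\phi\) induces a chain map
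\[ 1+\eta s:\ (M[\eta]/\eta^2,\ \partial)\longrightarrow(M[\eta]/\eta^2,\ \partial+p\eta e), \]
and \(s\) reduces to \(V_h\) modulo \(p\). Being a chain map means
\[ s\partial-\partial s=pe. \]
Let \(\bar x\in\bar M\) be a cocycle with lift \(x\in M\), and write \(\partial x=pz\), so that \(\Bock(\bar x)=\bar z\). Then \(\partial(sx)=p(sz-ex)\). Hence \(\Bock(V_h\bar x)=V_h\Bock(\bar x)-\bar e\bar x\), that is, \(\bar e=[V_h,\Bock]\) on cohomology.

Taking \(M=\HH^F\) proves part i. Taking fixed points and \(E=\Gmhat\) proves the corresponding statement for \(\HC^-\). The filtered map \(\HC^-\to\HP\) is an equivalence on \(\gr^i\) for \(i\leq0\), so part ii.\ follows by periodicity.
\end{proof}

\section{Degeneration}

\subsection{Torsors and loops}\label{subsec:torsors}

Let \(G/k\) be a finite commutative group scheme with co-Lie complex \(\ell_G\). Since \(BG\) is a commutative group stack, \(\LL BG\simeq BG\times G\), naturally in \(G\). Passing to the conormal complex of the constant loops gives \(L\Omega^1_{BG}[1]\simeq\OO_{BG}\otimes\ell_G\).

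All of our groups have \(\OO(G)=k[t]/t^N\) with \(N=p\) or \(p^2\). Then \(\pi_0\ell_G\) is spanned by \(dt\), and \(\pi_1\ell_G=(t^N)/(t^{N+1})\). Let \(c\in H^1(BG,L\Omega^1)\) and \(x\in H^0(BG,L\Omega^1)\) be the classes of \(dt\) and \(t^N\). Totaro's description of Hodge cohomology (\cite[Theorem 3.1]{Tot18}, \cite[\S4]{ABM21}) gives
\begin{equation}\label{eq:BG}
\Hdg(BG)=H^*(G,k)\otimes\Lambda(x)\otimes k[c].
\end{equation}

A \(G\)-torsor on a smooth variety \(X\) has a monodromy map \(\mu:\LL X\to\LL BG\to G\). It induces a ring homomorphism \(\mu^*:\OO(G)\to\HH_0(X)\). We use the same letter for a class on \(BG\) and its pullback to \(X\).

\begin{lemma}\label{lem:monodromy}
\begin{enumerate}
\item The element \(\mu^*t\) has HKR filtration at least \(1\), and its image in \(H^1(X,\Omega^1)\) is \(c\).
\item Let \(f:G\to\Ga\) be a homomorphism, and let \(y\in H^1(X,\OO)\subseteq\HH_{-1}(X)\) be the class of the induced \(\Ga\)-torsor. Then \(By=\pm\mu^*f\).
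\end{enumerate}
\end{lemma}

\begin{proof}
The map \(\mu\) sends constant loops to the identity, so \(\mu^*t\) has filtration at least \(1\). The first graded piece \(\Omega^1_X[1]\) is the conormal complex of \(X\to\LL X\). Part i.\ now follows from the functoriality of conormal complexes and the definition of \(c\).

The class \(By\) is the \(H^1(\sone)\)-component of the pullback of \(y\) along the evaluation map \(\sone\times\LL X\to X\). That pullback is adjoint to the map \(\LL X\to\LL B\Ga=B\Ga\times\Ga\). Its \(H^1(\sone)\)-component is the projection to \(\Ga\), which is \(f\circ\mu\).
\end{proof}

\subsection{Godeaux-Serre varieties}

\begin{definition}
A \emph{Godeaux-Serre variety} for \(G\) is a smooth projective variety \(X=Z/G\) obtained as follows. The scheme \(P\) is a product of projectivized representations of \(G\). The subscheme \(Z\subset P\) is a complete intersection of invariant sections of an ample equivariant line bundle \(L\), and \(G\) acts freely on \(Z\).
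\end{definition}

These exist in every dimension \(n\geq2\), and they can be chosen to lift to \(W(k)\) if \(G\) does \cite{Ser58,Ray79}, \cite[\S2]{BMS18}. We recall the construction. Let \(P\) be the projectivization of a large multiple of the regular representation. The nonfree locus then has codimension greater than \(n\). The quotient of the free locus is smooth and open in the projective scheme \(P/G\). A general \(n\)-dimensional linear section of the special fiber lies in this open subscheme and is smooth. Any lift of its equations gives a smooth lift.

The next lemma is essentially the weak Lefschetz theorem of \cite{ABM21}. We include the proof because we need surjectivity as well as injectivity.

\begin{lemma}\label{lem:lefschetz}
Let \(X\) be a Godeaux-Serre variety of dimension \(n\). Pullback from \([P/G]\) to \(X\), on Hodge and on de Rham cohomology, is bijective in degrees less than \(n\) and injective in degree \(n\).

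In particular, the cohomology of \(BG\) injects into that of \(X\) in degrees at most \(n\). In degrees less than \(n\), the cohomology of \(X\) is generated by classes from \(BG\) and first Chern classes.
\end{lemma}

\begin{proof}
Use the conormal triangle and the Koszul resolution of \(\OO_Z\). They exhibit the cone of \(\Omega^j_P\to L\Omega^j_Z\) as a finite extension of sums of complexes
\[ \Omega^{j-b}_P\otimes L^{-a-b}[a+b],\qquad 0\leq a\leq\dim P-n,\quad 0\leq b\leq j,\quad a+b>0. \]
By Bott vanishing and Serre duality, such a complex has cohomology only in degree \(\dim P-a-b\geq n-j\).

On the quotient stacks, \(L\Omega^j\) is filtered by the tensor products of \(L\Omega^i_{BG}\) with the relative \(L\Omega^{j-i}\). Each \(L\Omega^i_{BG}\) is a sum of copies of \(\OO\) in nonnegative cohomological degrees, and derived invariants preserve lower bounds. So the cone of
\[ R\Gamma([P/G],L\Omega^j)\to R\Gamma(X,\Omega^j) \]
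lies in cohomological degrees at least \(n-j\). This is the claim for Hodge cohomology, and the Hodge filtration gives it for de Rham cohomology. The last statements follow from the projective bundle formula for \([P/G]\to BG\).
\end{proof}

\subsection{Supersingular torsion}

Let \(C/W(k)\) be an elliptic curve with supersingular reduction, and let \(G\) be the special fiber of \(C[p]\). Then \(\OO(G)=k[t]/t^{p^2}\) and \(G\) is Cartier self-dual. Hence
\[ H^*(G,k)=\Ext^*_{\OO(G^\vee)}(k,k)=\Lambda(y)\otimes k[z],\qquad \deg y=1,\quad\deg z=2. \]
By \eqref{eq:BG}, \(\Hdg(BG)=\Lambda(x,y)\otimes k[c,z]\).

\begin{lemma}\label{lem:ssHKR}
In the HKR spectral sequence of \(BG\), we have \(d_r=0\) for \(r<p^2\).
\end{lemma}

\begin{proof}
Let \(2\leq r<p^2\), and suppose the earlier differentials vanish. They then vanish on \(BG\times BG\) too, by the K\"unneth formula. The classes \(y\) and \(z\) lie in \(H^*(\OO)\), so it remains to treat \(x\) and \(c\). These are primitive for the addition map \(m:BG\times BG\to BG\), so \(d_rx\) and \(d_rc\) are primitive. By their bidegrees, they have the form
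\[ d_rx=\alpha\,c^r+\beta\,yxc^{r-1},\qquad d_rc=\gamma\,yc^r+\delta\,zxc^{r-1}. \]
Apply \(m^*\). The coefficients of \(y\otimes xc^{r-1}\), \(y\otimes c^r\), and \(z\otimes xc^{r-1}\) are \(\beta\), \(\gamma\), and \(\delta\), so these vanish. The class \(c^r\) is primitive only if \(r\) is a power of \(p\). This leaves the case \(r=p\).

The formal group of a supersingular elliptic curve has an automorphism acting on \(dt\) by some \(\zeta\in\mathbb F_{p^2}\setminus\mathbb F_p\). It acts on \(x\) by \(\zeta^{p^2}=\zeta\), and on \(c^p\) by \(\zeta^p\neq\zeta\). Hence \(\alpha=0\).
\end{proof}

\begin{theorem}\label{thm:ss}
Let \(X\) be the special fiber of a \(2p\)-dimensional Godeaux-Serre variety for \(C[p]\) over \(W(k)\), with \(P\) a projective space. Then \(N(X)=\{\sTate,\sdRHP\}\), and Connes' operator \(\HH_{-1}(X)\to\HH_0(X)\) is nonzero.
\end{theorem}

\begin{proof}
Put \(n=2p\).

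\emph{The HKR spectral sequence degenerates.} For \(r<p^2\), Lemmas \ref{lem:lefschetz} and \ref{lem:ssHKR} show that \(d_r\) vanishes in degrees less than \(n\). By Lemma \ref{lem:duality}.ii, it vanishes in all degrees. For \(r\geq p^2\geq n\), consider \(d_r\) on \(H^s(\Omega^j)\) with \(j\geq1\). Its target is either zero or \(H^n(\Omega^n)\), which is not hit.

\emph{The Hodge-de Rham spectral sequence degenerates.} By Lemma \ref{lem:lefschetz}, the Poincar\'e series of \(\Hdg(X)\) agrees in degrees less than \(n\) with
\[ \frac{(1+T)^2}{(1-T^2)^3}=\frac{1}{(1-T)^2(1-T^2)}. \]
The geometric generic fiber \(X_{\bar K}\) of the lift is a free quotient of a smooth complete intersection by a linear action of \((\Z/p)^2\). By weak Lefschetz and the projective bundle formula, the same series computes its \'etale cohomology modulo \(p\) in degrees less than \(n\). Bhatt, Morrow, and Scholze proved \cite[Theorem 1.1]{BMS18} that
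\[ \dim_kH^m_{\dR}(X)\geq\dim_{\mathbb F_p}H^m_{\text{\'et}}(X_{\bar K},\mathbb F_p). \]
So every class of degree less than \(n\) survives, and Lemma \ref{lem:duality}.iii applies.

\emph{The other two do not degenerate.} The quotient of \(G\) by its Frobenius kernel is \(\alpha_p\). The composite \(f:G\to\alpha_p\subset\Ga\) is therefore a unit multiple of \(t^p\) in \(\OO(G)\), and we may take \(y\) to be its class. By Lemma \ref{lem:monodromy}, \(By\) has HKR filtration at least \(p\), and its image in \(H^p(X,\Omega^p)\) is a nonzero multiple of \(c^p\). The class \(c^p\) has degree \(n\), so it is nonzero by Lemma \ref{lem:lefschetz}. As \(\sHKR\) degenerates, \(By\neq0\). Hence \(\sTate\in N(X)\), and \(\sdRHP\in N(X)\) by \eqref{eq:count}.
\end{proof}

\subsection{Group schemes of order \(p\)}

The failure of \(\sHKR\) in the next two propositions is the example of \cite{ABM21}. The new assertions are those of degeneration.

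\begin{proposition}\label{prop:mu}
If \(X\) is a Godeaux-Serre variety for \(\mu_p\) of dimension \(n\geq2\), then \(\sHdR\) degenerates. If \(n=2p\), then \(N(X)=\{\sHKR,\sdRHP\}\).
\end{proposition}

\begin{proof}
We have \(\Hdg(B\mu_p)=\Lambda(x)\otimes k[c]\), where \(c\) is, up to a scalar, the Chern class of the standard character. The class \(x\) is a permanent cycle in \(\sHdR\), because \(H^0(B\mu_p,L\Omega^2)=0\). So \(\sHdR\) degenerates for \(X\), by Lemmas \ref{lem:lefschetz} and \ref{lem:duality}.

Let \(n=2p\), and consider either \(\sHKR\) or \(\sdRHP\). Classes of even degree less than \(n\) are polynomials in first Chern classes, so they are permanent cycles. By adjointness, no differential hits a class of even degree greater than \(n\).

Thus a nonzero \(d_r\) on degree \(m<n\) has \(m\) odd and \(m+2r-1\leq 2p\). Theorem \ref{thm:formula} gives \(r\geq p\), so \(m=1\) and \(r=p\). The part of degree \(1\) is a line. Therefore either the spectral sequence degenerates, or it has exactly two nonzero differentials, adjoint to each other and of rank one. In the second case, the total dimension drops by \(4\).

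Since \(t^p=0\), Lemma \ref{lem:monodromy} shows that \(c^p\) vanishes on the last page of \(\sHKR\). It is nonzero on the first page by Lemma \ref{lem:lefschetz}. Hence
\[ \dim\HH=\dim\Hdg-4=\dim H_{\dR}-4\leq\dim\HP. \]
By \eqref{eq:dims}, equality holds. So \(\sTate\) degenerates and \(\sdRHP\) does not.
\end{proof}

\begin{proposition}\label{prop:alpha}
Let \(X\) be a Godeaux-Serre variety for \(\alpha_p\) of dimension \(n\). If \(n=2\), then \(N(X)=\{\sHdR,\sTate\}\). If \(n=2p\), then \(N(X)=\{\sHdR,\sTate,\sHKR\}\).
\end{proposition}

\begin{proof}
For \(p\) odd, \(H^*(\alpha_p,k)=\Lambda(y)\otimes k[z]\). For \(p=2\), it is \(k[y]\), and we put \(z=y^2\). Here \(y\) is the class of the inclusion \(t:\alpha_p\to\Ga\). Under scaling by \(k^\times\), the classes \(y\) and \(c\) have weight \(1\), while \(x\) and \(z\) have weight \(p\).

By Lemma \ref{lem:monodromy}, \(By\) has image \(\pm c\neq0\) in \(H^1(X,\Omega^1)\). No HKR differential hits this group, so \(By\neq0\). Since \(B\) induces the de Rham differential on the graded pieces, we also get \(d_1y=\pm c\) in \(\sHdR\). Thus \(N(X)\) contains \(\sTate\) and \(\sHdR\).

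By Lemma \ref{lem:lefschetz}, the identity \(d_1y=\pm c\) holds on \(B\alpha_p\) too. There, \(d_1x=0\) for degree reasons. Also \(d_1z=0\), by weights if \(p\) is odd and by the Leibniz rule if \(p=2\). So the second page of \(\sHdR\) for \(B\alpha_p\) is \(\Lambda(x)\otimes k[z]\), and \(H^m_{\dR}(B\alpha_p)\) is pure of weight \(p\lceil m/2\rceil\). The differentials of \(\sdRHP\) preserve weights and have degree at least \(3\), so they vanish for \(B\alpha_p\). By Lemmas \ref{lem:lefschetz} and \ref{lem:duality}, they vanish for \(X\).

If \(n=2\), the only possible target of an HKR differential is the top class, so \(\sHKR\) degenerates. If \(n=2p\), then \(t^p=0\) and \(c^p\neq0\), so it does not.
\end{proof}

\subsection{Proof of Theorem \ref{thm:patterns}}

Part i.\ is Theorem \ref{thm:ss}.

For part ii., projective space, Theorem \ref{thm:ss}, and Propositions \ref{prop:mu} and \ref{prop:alpha} give the five sets
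\[ \emptyset,\quad \{\sTate,\sdRHP\},\quad\{\sHKR,\sdRHP\},\quad\{\sHdR,\sTate\},\quad\{\sHdR,\sTate,\sHKR\}. \]
By \eqref{eq:product}, products give \(\{\sHKR,\sTate,\sdRHP\}\), \(\{\sHdR,\sTate,\sdRHP\}\), and the whole quartet. These are the eight sets claimed.

For part iii., ordinarity means that the maps
\begin{equation}\label{eq:ordinary}
H^s_{\text{\'et}}(X,\Omega^j_{\log})\otimes_{\mathbb F_p}k\to H^s(X,\Omega^j)
\end{equation}
are isomorphisms \cite[\S7]{BK86}. Logarithmic forms are closed, so \(\sHdR\) degenerates, and
\[ \textstyle\bigoplus_jH^{m-j}_{\text{\'et}}(X,\Omega^j_{\log})\otimes k\cong H^m_{\dR}(X). \]
Topological cyclic homology has a finite motivic filtration with graded pieces \(R\Gamma(X,W\Omega^j_{\log})[j]\), and \(\TC(X)\to\HC^-(X)\) is a filtered map \cite[Theorem 1.12, \S8]{BMS19}. Put \(T=\TC(X)\otimes_{\Z_p}k\).

The composite \(T\to\HC^-(X)\to\HH(X)\) induces \eqref{eq:ordinary} on graded pieces, so it is a filtered equivalence. Hence \(\HC^-_*(X)\to\HH_*(X)\) is surjective, and \(\sTate\) degenerates. Likewise, the filtered map \(T[u^{\pm1}]\to\HP(X)\) is an equivalence on graded pieces. This identifies \(\sdRHP\) with the \(2\)-periodization of \(\sHKR\). \qed

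\subsection{Calabi-Yau varieties}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
Choose an even number \(m\) with \(n:=m(p-1)-1\geq2p^h\). Let \(G=\mu_p\) act on each factor of \(P=(\mathbb P^{p-1})^m\) through the regular representation. Thus the coordinate \(x_{i,a}\) on the \(i\)th factor has weight \(a\in\Z/p\). The action is free outside the \(p^m\) coordinate points.

Let \(L=\OO(p,\dots,p)\). The product \(f_0\) of all the coordinates has weight \(mp(p-1)/2\equiv0\). So \(f_0\) is an invariant section of \(L\), and \(\omega_P\cong L^{-1}\) equivariantly.

The invariant sections of \(L\) embed \(P/G\) in projective space. Indeed, the standard affine charts are the nonvanishing loci of the invariant sections \(\prod_ix_{i,a_i}^p\). The invariant ring of a chart is generated by monomials of degree at most \(p\), because any \(p\) elements of \(\Z/p\) have a nonempty subfamily with sum zero. Each such monomial is an invariant section of \(L\) divided by \(\prod_ix_{i,a_i}^p\).

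Let \(f\) be a general invariant section of \(L\), with zero scheme \(Z\). By Bertini's theorem, \(X=Z/G\) is a Godeaux-Serre variety of dimension \(n\). Lifting the coefficients of \(f\) lifts \(X\) to \(W(k)\). Since \(\det L\Omega^1_{BG}\) is trivial, adjunction on \([P/G]\) gives \(\omega_X\cong\OO_X\). Moreover, \(H^i(X,\OO)=H^i(Z,\OO)^G\) vanishes for \(0<i<n\), and \(H^n(X,\OO)=H^n(Z,\OO)\).

Frobenius acts on this last line by the coefficient of \(f_0^{p-1}\) in \(f^{p-1}\). That coefficient is nonzero for \(f=f_0\), and hence for general \(f\). As \(\omega_X\) is trivial, \(X\) is Frobenius split.

Let \(J\) be the line bundle on \(X\) attached to the standard character, so that \(J^p\cong\OO_X\). Let \(E\) have height \(i\leq h\), and put \(q=p^i\). By Lemma \ref{lem:lefschetz}, \(c_1(J)^q\neq0\) in \(H^q(X,\Omega^q)\).

Pulling back \(J\) along the evaluation map gives a rank one representation of \(E_\lambda^\vee\) on the stack of \(E_\lambda\)-loops in \(X\). By Cartier duality, the coordinate of \(E_\lambda\) acts on it by a function of weight \(1\). At \(\lambda=0\), this function is the Atiyah class \(\pm c_1(J)\) \cite[\S4.3]{Mun}. At \(\lambda=1\), it is an element \(v\in\HH^E_0(X)\) of filtration at least \(1\).

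Tensor products of line bundles correspond to addition in \(E\), so \([p]_E(v)=0\). The \(p\)-series is a unit multiple of \(v^q\), so \(v^q=0\). Hence \(c_1(J)^q\) is hit by some \(d_r\). Its bidegree forces \(r\leq q\), and Theorem \ref{thm:formula} forces \(r\geq q\). This proves i.

Taking \(E=\Gmhat\) shows that \(\sHKR\) does not degenerate. By Proposition \ref{prop:mu}, \(\sHdR\) degenerates, so \(\sdRHP\) does not, by \eqref{eq:count}. This proves ii.

Finally, as \(\omega_X\) is trivial, \(\HH^*(X)=\Ext^*_X(\Delta^*\Delta_*\OO_X,\OO_X)\) is Serre dual to \(\HH_*(X)\), and \(\wedge^jT_X\cong\Omega^{n-j}_X\). So iii.\ is the inequality \(\dim\HH<\dim\Hdg\).
\end{proof}

\section{Future work}\label{sec:future}

\subsection{The last two patterns}

After Theorem \ref{thm:patterns}, one implication between two members of the quartet is left undecided.

\begin{question}\label{q:last}
Let \(X/k\) be smooth and projective. If the noncommutative Hodge-de Rham spectral sequence of \(X\) degenerates, must the Hodge-de Rham spectral sequence degenerate?
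\end{question}

By \eqref{eq:count}, a counterexample has nondegenerate \(\sHKR\), and so has dimension greater than \(p\) \cite{AV20}. The weight \(p\) part of \(\Hdg(B\alpha_p)\) suggests a possible mechanism. In it, the class \(c^p\) is hit both by the Hodge-de Rham differential of \(yc^{p-1}\) and by the HKR differential of \(x\). We do not know how to separate this part from the weight \(1\) part, on which Connes' operator is nonzero.

\subsection{Removing the lift}

The Bockstein on de Rham cohomology can be defined through crystalline cohomology, with no lift of \(X\). Both sides of the formula in Theorem \ref{thm:formula}.ii therefore make sense for every smooth variety. We expect the formula to hold in that generality, but our proof uses the lift.

\end{document}
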